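\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}

\title{Foliations and complex structures without Nash approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a non-singular holomorphic foliation of a polydisc which is not a limit of $\C$-Nash foliations. This answers in the negative an approximation problem raised by Demailly and Gaussier, and the same holds over the reals. We also prove that the complex analogue of Nash's theorem fails for manifolds with boundary, even up to deformation: there is a compact complex manifold with boundary such that no nearby complex structure is locally $\C$-Nash, or is induced by an embedding transverse to an algebraic foliation. The obstruction comes from Hilbert's tenth problem.
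\end{abstract}

\maketitle

\section{Introduction}

Locally $\C$-Nash manifolds are complex manifolds with an atlas whose changes of charts are algebraic functions. E.\,Baro, J.\,de Vicente and M.\,Otero \cite{BDO} study the groups in this category, and show that the simply connected abelian ones are the universal coverings of abelian algebraic groups. A basic question about the category itself is how much of complex geometry it contains. Over the reals, every compact manifold is a Nash manifold \cite{Nash}. Over $\C$, holomorphic maps from Runge domains to projective varieties can be approximated by $\C$-Nash maps, by J.-P.\,Demailly, L.\,Lempert and B.\,Shiffman \cite{DLS} and Lempert \cite{Lempert}.

The next objects to approximate are those subject to an integrability condition, that is, foliations and complex structures. F.\,Bogomolov \cite{Bogomolov} conjectured that every compact complex manifold arises from a smooth embedding transverse to an algebraic foliation. Demailly and H.\,Gaussier \cite[\S 5]{DG} observed that this would be true, up to an arbitrarily small deformation, if holomorphic foliations of polynomially convex open sets could be approximated on compact subsets by Nash foliations. They left that approximation problem open. Such approximations exist near each point, by Frobenius' theorem, and they exist when the leaves are curves. We know of no earlier obstruction. Examples of non-algebraisable singular foliations, such as those of \cite{GT}, concern equivalence rather than approximation.

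We prove two results. The first is that the approximation problem has a negative answer, already on a polydisc: there is a completely integrable system $\partial z/\partial t_j=A_j(t,z)$ with analytic coefficients which is not a limit of completely integrable systems with Nash coefficients (Theorem\,\ref{foliations}). This holds in both the real and the complex case. The second is that there is a compact complex manifold with boundary such that no nearby complex structure has a $\C$-Nash atlas or an embedding of Bogomolov's kind (Theorem\,\ref{manifolds}). Thus locally $\C$-Nash manifolds are not dense among complex manifolds. The corresponding questions for manifolds without boundary, including Bogomolov's conjecture itself, are not settled here.

The argument compares two sets of balls in a space of connections. By Tarski's theorem, one can list the balls which contain an integrable Nash system. We show that one cannot list those which contain an integrable analytic system. For this we turn a Diophantine equation into a group presentation, and prove that the equation has no solution exactly when the presentation can be realised by analytic germs satisfying certain open conditions. The differential equation used in the reduction is that of J.\,Denef and L.\,Lipshitz \cite[\S 4]{DL}, and the encoding of a ring by elementary matrices goes back to A.\,I.\,Mal'cev \cite{Malcev}. The passage from germs to foliations uses A.\,Haefliger's method \cite{Haefliger}. Undecidability was applied to real algebraic geometry, for a different purpose, by A.\,Nabutovsky \cite{Nabutovsky}.

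\smallskip

\emph{Throughout, $\K$ denotes $\R$ or $\C$. A $\K$-Nash map is a $\K$-analytic semialgebraic map; equivalently, an analytic algebraic map with semialgebraic domain \cite[\S 2]{BDO}. Polydiscs in $\R^n$ are cubes, $0\in\N$, and r.e. stands for recursively enumerable. We fix $m=11$ and $n=2(m+3)=28$.}

\section{Groups of $\K$-analytic germs}\label{germs}

We use the following form of Matiyasevich's theorem.

\begin{fact}[\cite{Jones}]\label{H10}
The set of polynomials $P\in\Z[k_1,\dots,k_9]$ without zeros in $\N^9$ is not r.e.
\end{fact}

We first translate $P$ into a system of difference equations. Let $x_1,\dots,x_m$ be the coordinates of $\K^m$, and put $y=x_{10}$. The \emph{substitutions} are the following linear maps of $\K^m$:
\begin{itemize}
\item $c$, which halves all the coordinates;
\item $d_j$, for $j\le m$, which doubles $x_j$;
\item $\tau_i$, for $i\le 9$, which replaces $x_i$ by $x_i+y$.
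\end{itemize}
An \emph{elementary equation} is one of the form
\[
a+b=a',\qquad ab=a'\qquad\text{or}\qquad a\circ\sigma=a',
\]
where $a,b,a'$ are unknown functions and $\sigma$ is a substitution.

We now regard $x_1,\dots,x_m$ as unknowns, add an unknown $u$, and consider:
\begin{enumerate}
\item[(i)] the linear equations expressing each $x_j\circ\sigma$ in terms of $x_1,\dots,x_m$, such as $2(x_j\circ c)=x_j$ and $x_i\circ\tau_i=x_i+y$;
\item[(ii)] the equations $u\circ d_{10}=u$ and
\begin{equation}\label{DLeq}
(1-x_1)\cdots(1-x_9)\,P(x_1\partial_1,\dots,x_9\partial_9)\,u=x_{11}.
\end{equation}
\end{enumerate}
In \eqref{DLeq} we expand the product, and we replace each derivative $\partial_i a$, starting from the innermost, by a new unknown $v$ subject to
\begin{equation}\label{derivative}
v\circ d_{10}=v,\qquad a\circ\tau_i=a+yv+y^2v',
\end{equation}
where $v'$ is also new. After naming the intermediate sums and products, we get a finite system $\Sigma_P$ of elementary equations, which is computable from $P$.

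\begin{lemma}\label{difference}
$(1)$ If $P$ has no zeros in $\N^9$, then $\Sigma_P$ has a solution in $\R\{x_1,\dots,x_m\}$ in which the $x_j$ are the coordinates and all the unknowns vanish at $0$.

$(2)$ Let $(M,o)$ be a germ of $m$-dimensional $\K$-analytic manifold, and interpret the substitutions as arbitrary automorphisms of $(M,o)$. Suppose that the eigenvalues of $dc(o)$ are within $1/10$ of $1/2$. If $\Sigma_P$ has a solution in $\OO_{M,o}$ with all $x_j\neq0$, then $P$ has no zeros in $\N^9$.
\end{lemma}

\begin{proof}
(1) Take
\[
u=x_{11}\sum_{k\in\N^9}\frac{x_1^{k_1}\cdots x_9^{k_9}}{P(k)},
\]
which converges because $|P(k)|\ge1$. Taylor's formula gives solutions of \eqref{derivative}. Each unknown is then either a linear form or a multiple of $x_{11}$.

(2) Let $q$ be the order of $x_j$ at $o$. The initial form of $x_j$ is an eigenvector of $c$ with eigenvalue $1/2$. On forms of degree $q\geq 2$ all the eigenvalues of $c$ have modulus at most $(3/5)^2$, and on constants $c$ acts trivially. Hence $q=1$. The differentials $dx_j(o)$ are common eigenvectors of $d_1,\dots,d_m$ with distinct systems of eigenvalues, so they are linearly independent.

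Thus the $x_j$ are coordinates at $o$, and by (i) the substitutions are the standard ones in these coordinates. A germ is fixed by $d_{10}$ if and only if it does not depend on $y$. So \eqref{derivative} forces $v=\partial_ia$, and $u$ satisfies \eqref{DLeq}. If $u_k$ is the coefficient of $x_{11}x_1^{k_1}\cdots x_9^{k_9}$ in $u$, we get $P(k)u_k=1$ for all $k\in\N^9$.
\end{proof}

Next, we translate $\Sigma_P$ into a group presentation. Let $\Phi$ be the group of signed permutation matrices of size $3$. Write $\iota=-1\in\Phi$, and let $\iota_i\in\Phi$ change the sign of the $i$-th coordinate. Put $H=\Phi\times\{1,\kappa\}$, where $\kappa$ has order two.

The set $S_P$ of \emph{generators} consists of the elements of $H$, the substitutions, a symbol $e$, and a symbol $e_a$ for each unknown $a$ of $\Sigma_P$. For $g$ equal to $e$ or to some $e_a$, let $g^{ij}$ be the conjugate of $g$ by the permutation matrix sending $(1,2)$ to $(i,j)$. The \emph{relators} express the following:
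\begin{enumerate}
\item[(R1)] the multiplication table of $H$ holds, and $\kappa$ commutes with all generators;
\item[(R2)] each substitution commutes with $c$ and with $\Phi$;
\item[(R3)] if $g$ is $e$ or some $e_a$, then $g$ commutes with $\iota$, $\iota_3$ and $e^{13}$, and $(\iota_1g)^2=1$;
\item[(R4)] for each equation $a+b=a'$, $ab=a'$ or $a\circ\sigma=a'$ of $\Sigma_P$, we have respectively
\[
e_ae_b=e_{a'},\qquad [e_a^{12},e_b^{23}]=e_{a'}^{13},\qquad \sigma^{-1}e_a\sigma=e_{a'}.
\]
\end{enumerate}

Let $V=\K^m\times\K^3$, with coordinates $(x,w)$, and identify $\K^n$ with $V\oplus V$. We regard $\K^m\subset V$ as subspaces of the first summand. Let $E_{ij}$ denote the matrix units. We let the generators other than $\kappa$ act linearly on $V$:
\begin{itemize}
\item $\Phi$ acts on $w$, and the $d_j$ and $\tau_i$ act on $x$;
\item $c$ acts as $\frac12\id_V$;
\item $e$ acts on $w$ by $1+E_{12}$, and each $e_a$ acts trivially.
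\end{itemize}
Let $L_s$ be the diagonal action of the generator $s$ on $V\oplus V$, and put $L_\kappa=\id\oplus(-\id)$. The $L_s$ satisfy (R1)--(R4). Since $\dim V$ is even, they all have positive determinant; this is the only purpose of the second summand.

If $P$ has no zeros in $\N^9$, take the solution given by Lemma\,\ref{difference}(1). Let $\rho(e_a)$ act on the first summand by
\[
(x,w)\mapsto\big(x,(1+a(x)E_{12})w\big)
\]
and trivially on the second, and put $\rho(s)=L_s$ for the other generators. These germs are real analytic, they satisfy (R1)--(R4), and the linear part of $\rho(s)$ is $L_s$.

We now prove a converse. Let $D_r$ be the Euclidean ball of radius $r$ about $0$ in $\K^n$. We fix rational numbers $1\gg r_1\gg r_2\gg\varepsilon>0$, each small enough with respect to the previous one for the proof below. Up to renaming the unknowns, only finitely many words and linear maps occur in that proof, so \emph{these numbers do not depend on $P$}.

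A family of $C^1$ maps $f_s:\overline D_1\to\K^n$, $s\in S_P$, is \emph{admissible} if it satisfies the following two conditions.
\begin{enumerate}
\item[(A1)] $\|f_s-L_s\|_{C^1}<\varepsilon$ for all $s$.
\item[(A2)] Let $\Theta=|H|^{-1}\sum_{h\in H}L_h^{-1}f_h$. For each $j\le m$, the block $\partial w_1/\partial w_2$ of the differential of $\Theta f_{e_{x_j}}\Theta^{-1}$ is non-zero at some point of $\K^m\cap D_{r_2}$.
\end{enumerate}
For a word $R$ in the generators, $f_R$ denotes the corresponding composition.

\begin{proposition}\label{rigidity}
Let $(f_s)$ be an admissible family such that $f_R\circ f_R=\id$ on $D_{r_1}$ for every relator $R$. Suppose that the $f_s$ are analytic near $0$, on a ball containing $D_{r_1}$, for some $\K$-analytic structure compatible with the $C^1$ structure. Then $P$ has no zeros in $\N^9$.
\end{proposition}

\begin{proof}
\emph{Step} 1. \emph{The relators hold on $D_{r_1/2}$.} Let $F=f_R$, which is $C^1$-close to the identity. For $z\in D_{r_1/2}$ we have
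\[
2(z-Fz)=(F-\id)(Fz)-(F-\id)(z).
\]
The right-hand side has norm at most $|z-Fz|$. Hence $Fz=z$.

\emph{Step} 2. \emph{There is a common fixed point.} The map $\Theta$ is $C^1$-close to the identity, and near $D_{r_2}$ it satisfies $\Theta f_h=L_h\Theta$ for $h\in H$. Hence the fixed set $M'$ of $f_\kappa$ and the common fixed set $M$ of $f_\kappa$ and $f_\iota$, both taken inside $\Theta^{-1}(D_{r_2})$, are connected analytic submanifolds. They correspond under $\Theta$ to $V$ and $\K^m$ respectively, and $H$ fixes $M$ pointwise.

Let $g$ be $e$ or some $e_a$. By (R1) and (R3), the elements $\iota_1g$, $\iota$, $\iota_3$ and $\kappa$ are commuting involutions. The same averaging conjugates the action of the group that they generate to its linear model. In that model $\iota_1g$ fixes $\K^m$ pointwise. Therefore $f_g$ fixes $M$ pointwise.

The contraction $f_c$ has a unique fixed point $o$, which is close to $0$. By (R1) and (R2), it is fixed by $H$ and by all substitutions. In particular $o\in M$, so $o$ is fixed by all the generators, and they all preserve the germs of $M$ and $M'$ at $o$.

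\emph{Step} 3. \emph{The action on the normal bundle.} Let $N$ be the normal bundle of $M$ in $M'$. The group $\Phi$ acts on each fibre by its standard representation, which is absolutely irreducible. So $N=\mathcal L\otimes\K^3$ for a line bundle $\mathcal L$, and the endomorphisms of $N$ are canonically $3\times3$ matrices of analytic functions on $M$.

Let $T_g$ be the matrix by which $f_g$ acts, for $g$ as in Step 2. The involution $\iota_1T_g$ commutes with $\iota_3$. By the linearisation in Step 2, it is the identity on the third coordinate and has eigenvalues $1$ and $-1$ on the first two. Hence
\[
T_g=\begin{pmatrix}p&\alpha&0\\ \beta&p&0\\0&0&1\end{pmatrix},\qquad p^2-\alpha\beta=1.
\]

Take first $g=e$. By (A1), $T_e(o)$ does not preserve the second coordinate axis, so $\alpha(o)\ne0$. The $(1,2)$ entries of $T_eT_e^{13}$ and $T_e^{13}T_e$ are $\alpha$ and $p\alpha$. By (R3) they are equal, so $p=1$ and $\beta=0$ near $o$.

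Now take $g=e_a$. Since $T_g$ commutes with $T_e^{13}$, it commutes with $E_{13}$, and again $p=1$ and $\beta=0$. Thus $T_{e_a}=1+aE_{12}$ for a germ in $\OO_{M,o}$, which we denote by $a$.

\emph{Step} 4. \emph{These germs solve $\Sigma_P$.} A substitution $\sigma$ commutes with $\Phi$, so it acts on $N$ through $\mathcal L$. Conjugation by it therefore takes $1+aE_{12}$ to $1+(a\circ f_\sigma)E_{12}$. Moreover,
\[
[1+aE_{12},\,1+bE_{23}]=1+abE_{13}.
\]
So (R4) says that the germs $a$ solve $\Sigma_P$, when each $\sigma$ is interpreted as $f_\sigma|_M$. By (A2), $T_{e_{x_j}}$ is not the identity on the connected manifold $M$, so the germ $x_j$ is non-zero. We conclude by (A1) and Lemma\,\ref{difference}(2).
\end{proof}

\section{Flat connections}\label{connections}

Let $Q\subset\R^n$ and $B\subset\K^n$ be the open unit polydiscs. A \emph{connection} is a $C^1$ map
\[
A:\overline Q\times\overline B\to\mathrm{Hom}_\R(\R^n,\K^n).
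\]
Transport along a path $t(\lambda)$ in $Q$ is obtained by solving $\dot z=A(t,z)\dot t$, and it is \emph{defined} at a point if the solution stays in $B$.

We say that $A$ is \emph{$\K$-flat} if the equation $dz=A\,dt$ defines a foliation and the fibres $\{t\}\times B$ have $\K$-analytic structures, compatible with their $C^1$ structure, for which transport is analytic. These structures need not be the standard ones. A \emph{rational ball} is an open ball for the $C^1$ norm with rational radius, whose centre is a polynomial map with rational coefficients in the real coordinates.

An \emph{integrable system} is a $\K$-analytic map $A(t,z)$, with values in the $n\times n$ matrices and defined near the closed unit polydisc of $\K^n\times\K^n$, such that $dz=A\,dt$ satisfies the Frobenius condition. Restricting to real $t$, we regard it as a $\K$-flat connection.

A \emph{$P$-marking} of a connection consists of the following data:
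\begin{itemize}
\item a point $t_0\in Q$ and a polynomial embedding $\theta:\overline D_3\to B$;
\item for each $s\in S_P$, a piecewise linear loop $\ell_s$ in $Q$ based at $t_0$;
\item for each relator $R$, a piecewise linear homotopy, with fixed base point, from the loop given by the word $R^2$ to the constant loop.
\end{itemize}
We concatenate loops in the order in which their transports are composed. All the data must be defined over $\Q$, and must satisfy:
\begin{enumerate}
\item[(M1)] the transport $h_s$ along $\ell_s$ is defined on $\theta(\overline D_1)$, with values in $\theta(D_3)$, and the family $f_s=\theta^{-1}h_s\theta$ is admissible;
\item[(M2)] transport along every loop of each homotopy is defined on $\theta(\overline D_{r_1})$.
\end{enumerate}

\begin{lemma}\label{markings}
$(1)$ If a $\K$-flat connection has a $P$-marking, then $P$ has no zeros in $\N^9$.

$(2)$ There is a set $\mathcal B_P$ of rational balls, r.e. uniformly in $P$, such that every connection in one of these balls has a $P$-marking, and every smooth connection with a $P$-marking lies in one of them.
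\end{lemma}

\begin{proof}
(1) By flatness and (M2), $f_R\circ f_R=\id$ on $D_{r_1}$ for each relator $R$. The $f_s$ are analytic for the structure pulled back by $\theta$. So Proposition\,\ref{rigidity} applies.

(2) Conditions (M1) and (M2) amount to finitely many strict inequalities on the transports and their first derivatives, over compact sets of initial points and homotopy parameters. For a rational polynomial connection $\widetilde A$ and rational data, these transports and derivatives can be computed to any precision by Picard iteration, as long as they are defined. Gronwall's inequality bounds their variation when $\widetilde A$ is replaced by a connection at $C^1$ distance less than $\eta$. The bound is $\eta$ times a constant which is computable from the data and from a bound for $\|\widetilde A\|_{C^2}$, provided that $\eta$ is small in terms of the same quantities.

Run through all data, all $\widetilde A$, all rational $\eta$ and all precisions. List the ball with centre $\widetilde A$ and radius $\eta$ whenever these estimates verify (M1) and (M2) throughout it. If $A$ is smooth and has a marking, then the inequalities hold with a uniform margin near $A$. Taking $\widetilde A$ close enough to $A$ in the $C^2$ norm, we find a listed ball containing $A$.
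\end{proof}

To construct marked integrable systems we use the Gromov--Phillips theorem.

\begin{fact}[\cite{Gromov,Phillips}]\label{GP}
Let $\Omega$ be a manifold without compact components, and let $E$ be a foliated manifold with normal bundle $\nu$. If $g_0:\Omega\to E$ is covered by a fibrewise surjective bundle map $T\Omega\to\nu$, then $g_0$ is homotopic to a smooth map transverse to the foliation.
\end{fact}

\begin{proposition}\label{existence}
If $P$ has no zeros in $\N^9$, then some integrable system has a $P$-marking.
\end{proposition}

\begin{proof}
Let $\rho$ be the family of real analytic germs constructed in Section\,\ref{germs}. We work over $\R$ until Step 4.

\emph{Step} 1. Let $K$ be the finite $2$-complex with one loop for each generator and one $2$-cell for the \emph{square} of each relator. Embed $K$ piecewise linearly in $Q$, and let $\Omega\subset Q$ be an open regular neighbourhood of it. Suspending $\rho$ gives a real analytic manifold $E\supset\Omega$ with an analytic foliation of codimension $n$, in which $\Omega$ is a leaf with holonomy $\rho$.

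The normal bundle of this leaf is trivial. Indeed, it can be framed over the $1$-skeleton of $K$ because $\det L_s>0$. The obstruction to extending the framing over a $2$-cell lies in $\pi_1(\mathrm{GL}_n^+(\R))=\Z/2$. It vanishes, because the cell is attached along $R^2$ and $L_R=\id$.

\emph{Step} 2. By Fact\,\ref{GP}, there is a smooth homotopy $G:\Omega\times[0,1]\to E$ from the inclusion to a map $g$ transverse to the foliation. By the Whitney--Grauert approximation theorem \cite{Grauert}, we may take $g$ analytic. Choose a smooth function $\lambda:\Omega\to[0,1]$ which is $0$ near $K$ and $1$ outside a compact subset of $\Omega$.

Compose $t\mapsto G(t,\lambda(t))$ with the local first integrals of the foliation. This gives a Haefliger cocycle on $\Omega$: smooth local maps to $\R^n$, related by germs of analytic diffeomorphisms. Outside a compact set these local maps are themselves analytic local diffeomorphisms, since $\dim\Omega=n$. So there they are related by analytic germs to the inclusion $\Omega\to\R^n$. Adding the identity map near $\R^n\setminus\Omega$, we extend the cocycle to all of $\R^n$.

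\emph{Step} 3. Take the graph of this cocycle \cite{Haefliger}, obtained by gluing neighbourhoods of the graphs of the local maps by the transition germs. It is an analytic manifold $\mathcal E$ of dimension $2n$, with a submersion to $\R^n$, an analytic foliation transverse to the fibres, and a smooth section $s$. Near $K$ the section lies in one leaf, and the holonomy along $s(K)$ is $\rho$.

The vertical tangent bundle is trivial along $s$, because the base is contractible. So there is a smooth fibre-preserving embedding $[-2,2]^n\times[-2,2]^n\to\mathcal E$ sending $(t,0)$ to $s(t)$. Approximate it in the $C^1$ norm by an analytic embedding, and pull back the foliation. We get a real integrable system with a leaf which contains a copy of $K$, inside the open unit cube, with holonomy $\rho$.

\emph{Step} 4. Suppose that $\K=\C$. The system extends holomorphically to $\mathcal V^{2n}$, where $\mathcal V\subset\C$ is a simply connected neighbourhood of $[-1,1]$ invariant under conjugation. There is a conformal map of $\mathcal V$ onto a disc about $0$ of radius greater than $1$ which sends $[-1,1]$ into $(-1,1)$. Applying it to each coordinate, we obtain a complex integrable system with the same property as in Step 3.

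\emph{Step} 5. Project the loops and $2$-cells of the copy of $K$ to $Q$. This gives a base point, loops and homotopies. Let $\theta_0$ be an analytic germ, with values in the fibre over the base point, which conjugates $\rho$ to the holonomy. Put $\theta(z)=\theta_0(\delta z)$ with $\delta>0$ small.

Then (M2) holds. Also $f_s(z)=\delta^{-1}\rho(s)(\delta z)$, so (A1) holds. We have $\Theta=\id$, and the block in (A2) is $\delta x_j$, so (A2) holds too. All these conditions are open, so we may perturb the data to make them piecewise linear or polynomial, and rational.
\end{proof}

\begin{cor}\label{notre}
The set of rational balls which contain an integrable system is not r.e.
\end{cor}

\begin{proof}
By Lemma\,\ref{markings} and Proposition\,\ref{existence}, $P$ has no zeros in $\N^9$ if and only if some ball of $\mathcal B_P$ contains an integrable system. Now apply Fact\,\ref{H10}.
\end{proof}

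\section{$\K$-Nash foliations}

A non-singular foliation of an open subset of $\K^N$ is \emph{$\K$-Nash} if its field of tangent planes is locally given by $\K$-Nash functions. Nothing is required of its leaves. Algebraic foliations are examples, and so are their pull-backs by transverse $\K$-Nash maps. If a foliation near the closed unit polydisc is close to that of an integrable system, then it is again given by an integrable system, whose coefficients are $\K$-Nash when the foliation is.

\begin{theorem}\label{foliations}
Let $\K$ be $\R$ or $\C$. There exist $\eta>0$ and a non-singular $\K$-analytic foliation $\FF$ of codimension $28$, defined near the closed unit polydisc of $\K^{56}$, with the following property. No $\K$-Nash foliation defined near that polydisc has its tangent field within $\eta$ of that of $\FF$ in the $C^1$ norm on the polydisc.
\end{theorem}

\begin{proof}
Otherwise, every rational ball containing an integrable system would contain one with $\K$-Nash coefficients. By Corollary\,\ref{notre}, it suffices to show that the set of rational balls containing such a Nash system is r.e.

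For either choice of $\K$, the coefficients of a Nash system extend to a holomorphic algebraic map on some complex neighbourhood of the closed polydisc. After shrinking the neighbourhood this map is semialgebraic \cite[\S 2]{BDO}. So it is a member $A_b$ of a semialgebraic family defined over $\Q$, and these families can be listed.

Fix such a family and a rational ball. Consider the assertion that, for some real value of the parameter $b$, the set $A_b$ is the graph of a holomorphic map on a complex neighbourhood of the closed polydisc, which is real on real points if $\K=\R$, satisfies the Frobenius condition, and lies in the ball. This is a first-order sentence about the ordered field $\R$, so it can be decided by Tarski's algorithm. Running through all families and all balls gives the required enumeration.
\end{proof}

By Cauchy's estimates on a slightly larger polydisc, we obtain the answer to the problem in \cite[\S 5]{DG}.

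\begin{cor}\label{DGproblem}
There is a non-singular holomorphic foliation of an open polydisc which cannot be approximated by $\C$-Nash foliations uniformly on compact subsets.
\end{cor}

\section{Locally $\C$-Nash manifolds}

In this section $\K=\C$. We build complex manifolds from connections in such a way that the foliation survives every small deformation of the complex structure. The leaves will contain projective planes.

Let $N=3n+2$. Write the points of $\PP^N$ as $[v:\Xi]$, where $v\in\C^3$ and $\Xi$ is a complex $n\times3$ matrix. Let $W=\{v\neq0\}$, and define
\[
\varpi:W\to\R^n,\qquad \varpi([v:\Xi])=\mathrm{Re}\,(\Xi\bar v)/|v|^2 .
\]
For $t\in\R^n$, the plane $\Lambda_t=\{[v:tv^{T}]\}$ is contained in $\varpi^{-1}(t)$. Fix $v_0=(1,0,0)$. We identify $\R^n\times\C^n$ with the \emph{slice} of $W\times\C^n$ formed by the points $([v_0:tv_0^T],z)$.

Let $A$ be a smooth connection, defined on any open subset of $\R^n\times\C^n$. Let $J_A$ be the almost complex structure on the corresponding open subset of $W\times\C^n$ whose $(1,0)$-forms are spanned by those of $W$ and by the components of
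\[
dz-A(\varpi,z)\,d\varpi .
\]
For $A=0$ this is the standard structure $J_0$. If $A$ is an integrable system, then $J_A$ is integrable, because the local first integrals of $A$, composed with $\varpi\times\id$, are $J_A$-holomorphic.

We need the following consequence of the implicit function theorem.

\begin{fact}[{\cite[Ch.\,3]{MS}, \cite{Kodaira}}]\label{spheres}
Let $u_0:\PP^1\to(Y,J_0)$ be a holomorphic embedding in a complex manifold, such that $u_0^*TY$ is a sum of line bundles of non-negative degree. Given $l$, let $k$ be large enough. Consider the pairs $(J,u)$ near $(J_0,u_0)$, where $J$ is a $C^k$ almost complex structure and $u:\PP^1\to Y$ is $J$-holomorphic. They form a Banach manifold of class $C^l$, and $(J,u)\mapsto(J,u(0))$ is a submersion. For fixed integrable $J$, the maps $u$ form a complex manifold with tangent spaces $H^0(\PP^1,u^*TY)$, and evaluation is holomorphic.
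\end{fact}

Let $W_1=\{\|\Xi\|\le|v|\}\times\overline B\subset W\times\C^n$.

\begin{lemma}\label{stability}
There are $k\in\N$, rational numbers $\varepsilon_1,C>0$, and a neighbourhood $U$ of the origin in the slice, with the following properties. Let $J$ be an integrable structure of class $C^k$ on $W_1$ with $\|J-J_0\|_{C^k}<\varepsilon_1$.

$(1)$ There is a $J$-holomorphic foliation $\FF_J$ of codimension $n$ near $\Lambda_0\times\{0\}$. Along each holomorphic sphere close to a line of $\Lambda_0\times\{0\}$, its tangent bundle is the sum of the summands of positive degree of $TW_1$. It cuts $U$ in a $\C$-flat connection $A_J$.

$(2)$ If $A$ is any smooth connection with $\|J_A-J_0\|_{C^k}<\varepsilon_1$, then
\[
\|A_J-A\|_{C^1(U)}\le C\,\|J-J_A\|_{C^k}.
\]
\end{lemma}

\begin{proof}
(1) For $J_0$, a line of $\Lambda_0\times\{0\}$ has normal bundle $\OO(1)^{N-1}\oplus\OO^n$. This bundle is rigid. The lines of $\Lambda_0$ form a compact family, so Fact\,\ref{spheres} applies to all of them uniformly. Hence along each nearby $J$-holomorphic sphere $Z$ the tangent bundle is
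\[
\OO(2)\oplus\OO(1)^{N-1}\oplus\OO^n .
\]
Let $\FF_Z$ be the sum of the summands of positive degree. It is a canonical subbundle, and it depends holomorphically on $Z$.

We claim that the fibre $\FF_{Z,p}$ at a point $p\in Z$ does not depend on $Z$. Let $\mathcal M_{J,p}$ be the complex manifold of these spheres through $p$. For $J=J_0$ it is a neighbourhood of a line in the space $\PP^{N-1}$ of lines through $p$; this line is a pencil in a plane close to $\Lambda_0$. By Fact\,\ref{spheres}, $\mathcal M_{J,p}$ is a small deformation of that neighbourhood, in as many derivatives as we wish if $k$ is large.

Now apply Fact\,\ref{spheres} inside $\mathcal M_{J,p}$. Lines of $\PP^{N-1}$ can be moved freely together with a point and a tangent direction. So every point of a fixed smaller connected neighbourhood of the pencil lies on holomorphic spheres of $\mathcal M_{J,p}$ whose tangent directions fill an open set. The map $Z\mapsto\FF_{Z,p}$ is holomorphic, and it takes values in one affine chart of a Grassmannian, since $\FF_{Z,p}$ is close to $TW$. So it is constant on these spheres. Its differential therefore vanishes on that neighbourhood, which proves the claim.

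The $\FF_Z$ thus define a holomorphic distribution $\FF_J$. Its Frobenius tensor $\Lambda^2\FF_J\to TW_1/\FF_J$ vanishes along each $Z$, because the source is a sum of line bundles of positive degree and the target is trivial. So $\FF_J$ is a foliation. It is close to the foliation by the level sets of $z$, so it is transverse to the slice and cuts it in a connection $A_J$. The local first integrals of $\FF_J$ show that $A_J$ is $\C$-flat.

(2) We extend the definition of the plane field along $U$ to almost complex structures. For $p=(t,z)\in U$, let $u_p$ be a parametrised line of $\Lambda_t\times\{z\}$ with $u_p(0)=p$, chosen smoothly in $p$. For $J$ near $J_0$, the implicit function theorem gives a unique $J$-holomorphic map $u_{J,p}$ with $u_{J,p}(0)=p$ which differs from $u_p$ by an element of a fixed complement to the kernel of the linearised problem.

Let $\FF_J(p)$ be the set of values at $0$ of the solutions of the linearised equation along $u_{J,p}$ which vanish at $\infty$. These solutions form a space of real dimension $2N+2$. Evaluation at $0$ kills the two-dimensional subspace coming from reparametrisations, and it has rank $2N$ for $J=J_0$. So it has rank $2N$ for all nearby $J$. For large $k$, the map $(J,p)\mapsto\FF_J(p)$ is therefore of class $C^2$ near $(J_0,0)$. After shrinking $\varepsilon_1$ and $U$, it follows that $J\mapsto\FF_J$ is Lipschitz from $C^k$ to $C^1(U)$. For integrable $J$ we recover the plane field of (1).

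It remains to check that $\FF_{J_A}$ is the kernel of $\vartheta=dz-A\,d\varpi$. Both $\varpi$ and $z$ are constant on $u_p$. So $u_p$ is $J_A$-holomorphic, and $u_{J_A,p}=u_p$. Moreover, the form $d\vartheta=-dA\wedge d\varpi$ vanishes when contracted with a vector tangent to $u_p$. Hence the lift to $\ker\vartheta$ of any holomorphic section of $TW$ along the line solves the linearised equation. The values at $0$ of those lifts which vanish at $\infty$ fill $\ker\vartheta$, as required.
\end{proof}

Let $Z$ be a smooth complex algebraic variety with an algebraic foliation. A smooth embedding $Y\to Z$ is \emph{transverse} if the foliation is non-singular along $Y$ and $TY$ maps isomorphically onto its normal bundle. The local first integrals then define a complex structure on $Y$. These are the structures in Bogomolov's conjecture.

\begin{lemma}\label{semialgebraic}
Let $X$ be a compact subset of $W\times\C^n$, and let $J$ be a smooth complex structure near $X$. Suppose that $J$ has a $\C$-Nash atlas, or is induced by a transverse embedding. Then, for every $k$, it is a $C^k$ limit on $X$ of integrable semialgebraic structures of class $C^k$ defined near $X$.
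\end{lemma}

\begin{proof}
In the first case, finitely many charts covering $X$ form a real Nash manifold $Z$, whose complex structure is a semialgebraic tensor. In the second case, let $Z$ be the foliated variety. In both cases $J$ is induced by a smooth map $g$ from a neighbourhood of $X$ to $Z$.

By \cite[Thm.\,III.1.1]{Shiota}, $Z$ has a semialgebraic $C^{k+2}$ embedding in a Euclidean space, and hence a semialgebraic $C^{k+1}$ tubular retraction. Approximating $g$ by a polynomial map and retracting, we approximate it in the $C^{k+1}$ norm near $X$ by a semialgebraic map to $Z$. This map is still a local diffeomorphism in the first case, and still transverse in the second. The structure that it induces is integrable, semialgebraic, and $C^k$-close to $J$.
\end{proof}

\begin{theorem}\label{manifolds}
There exist a complex manifold $(Y,J)$ of dimension $114$, a compact domain $X\subset Y$ with smooth boundary, $k\in\N$ and $\eta>0$ with the following property. No complex structure on a neighbourhood of $X$ which is within $\eta$ of $J$ in the $C^k$ norm on $X$ has a $\C$-Nash atlas, or is induced by an embedding transverse to an algebraic foliation.
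\end{theorem}

\begin{proof}
Suppose not. Take $k$, $\varepsilon_1$ and $C$ as in Lemma\,\ref{stability}. By Lemma\,\ref{semialgebraic}, for every integrable system $A$ the structure $J_A$ is a $C^k$ limit, on each compact subset of its domain, of integrable semialgebraic structures. We will deduce that the set of polynomials without zeros in $\N^9$ is r.e.

For $0<\delta<1$ and $p=(t,z_0)\in\overline Q\times\overline B$, consider the chart
\[
\chi_{p,\delta}:W_1\to W\times\C^n,\qquad
([v:\Xi],z)\mapsto\big([v:tv^T+\delta^2\Xi],\,z_0+\delta z\big).
\]
Let $X_\delta$ be the union of the images of these charts, which is a compact semialgebraic set. The pull-back of $J_A$ by $\chi_{p,\delta}$ is $J_{A'}$, where
\begin{equation}\label{rescale}
A'(t',z')=\delta A(t+\delta^2t',\,z_0+\delta z').
\end{equation}

Call $P$ \emph{certified} if there are rational numbers $0<\delta<1$ and $\eta'>0$, a rational polynomial connection $\widetilde A$, and an integrable semialgebraic $C^k$ structure $J'$ near $X_\delta$, such that:
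\begin{enumerate}
\item[(a)] in each chart $\chi_{p,\delta}$, both $J'$ and $J_{\widetilde A}$ are within $\varepsilon_1$ of $J_0$, and within $\eta'$ of each other, in the $C^k$ norm;
\item[(b)] for some ball of $\mathcal B_P$, the distance from $\widetilde A$ to its centre, plus $C\delta^{-3}\eta'$, is less than its radius.
\end{enumerate}
Integrability is the vanishing of the Nijenhuis tensor. So the set of certified polynomials is r.e., by Lemma\,\ref{markings}(2) and by Tarski's algorithm applied to semialgebraic families, as in Theorem\,\ref{foliations}.

Suppose that $P$ is certified. By (a) and Lemma\,\ref{stability}(1), $J'$ has a holomorphic foliation near each plane $\Lambda_t\times\{z_0\}$. For nearby planes these foliations agree, since they are characterised by the same spheres. So they cut the slice in a $\C$-flat connection $A_{J'}$ on $\overline Q\times\overline B$. By Lemma\,\ref{stability}(2) and \eqref{rescale},
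\[
\|A_{J'}-\widetilde A\|_{C^1}\le C\delta^{-3}\eta'.
\]
By (b), $A_{J'}$ has a $P$-marking. Hence $P$ has no zeros in $\N^9$, by Lemma\,\ref{markings}(1).

Conversely, suppose that $P$ has no zeros in $\N^9$. By Proposition\,\ref{existence} and Lemma\,\ref{markings}(2), some ball of $\mathcal B_P$ contains an integrable system $A$. By \eqref{rescale}, if $\delta$ is small then $J_A$ is defined near $X_\delta$ and is within $\varepsilon_1/2$ of $J_0$ in every chart. Fix such a $\delta$, and then take $\eta'$ small. Choose a rational polynomial $\widetilde A$ close enough to $A$ in the $C^k$ norm, and an integrable semialgebraic $J'$ close enough to $J_A$ on $X_\delta$. Then (a) and (b) hold, so $P$ is certified.

This contradicts Fact\,\ref{H10}. Finally, $\dim_\C(W\times\C^n)=4n+2=114$.
\end{proof}

\begin{remark}
The examples in Theorems\,\ref{foliations} and \ref{manifolds} are among those built from the germs $\rho$. The proofs show that some polynomial $P$ without zeros gives an example, but they do not exhibit a simple one, and we have not tried to reduce the dimensions. The boundary in Theorem\,\ref{manifolds} is essential to the method: a zero $k$ of $P$ obstructs the Taylor coefficient $u_k$, so the construction uses infinitely many independent obstructions, whereas those of a closed complex manifold lie in a finite-dimensional space.
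\end{remark}

\begin{thebibliography}{99}

\bibitem{BDO}
E.~Baro, J.~de Vicente, and M.~Otero.
\newblock Locally $\C$-Nash groups.
\newblock arXiv:1707.08171.

\bibitem{Bogomolov}
F.~Bogomolov.
\newblock Complex manifolds and algebraic foliations.
\newblock Preprint RIMS-1084, Kyoto, 1996.

\bibitem{DG}
J.-P.~Demailly and H.~Gaussier.
\newblock Algebraic embeddings of smooth almost complex structures.
\newblock {\em J. Eur. Math. Soc.}, 19:3391--3419, 2017.

\bibitem{DLS}
J.-P.~Demailly, L.~Lempert, and B.~Shiffman.
\newblock Algebraic approximations of holomorphic maps from Stein domains to projective manifolds.
\newblock {\em Duke Math. J.}, 76:333--363, 1994.

\bibitem{DL}
J.~Denef and L.~Lipshitz.
\newblock Power series solutions of algebraic differential equations.
\newblock {\em Math. Ann.}, 267:213--238, 1984.

\bibitem{GT}
Y.~Genzmer and L.~Teyssier.
\newblock Existence of non-algebraic singularities of differential equation.
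\newblock {\em J. Differential Equations}, 248:1256--1267, 2010.

\bibitem{Grauert}
H.~Grauert.
\newblock On Levi's problem and the imbedding of real-analytic manifolds.
\newblock {\em Ann. of Math.}, 68:460--472, 1958.

\bibitem{Gromov}
M.~Gromov.
\newblock Stable mappings of foliations into manifolds.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 33:707--734, 1969.

\bibitem{Haefliger}
A.~Haefliger.
\newblock Homotopy and integrability.
\newblock In {\em Manifolds, Amsterdam 1970}, Lecture Notes in Math. 197, pages 133--163. Springer, 1971.

\bibitem{Jones}
J.\,P.~Jones.
\newblock Universal Diophantine equation.
\newblock {\em J. Symbolic Logic}, 47:549--571, 1982.

\bibitem{Kodaira}
K.~Kodaira.
\newblock A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds.
\newblock {\em Ann. of Math.}, 75:146--162, 1962.

\bibitem{Lempert}
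L.~Lempert.
\newblock Algebraic approximations in analytic geometry.
\newblock {\em Invent. Math.}, 121:335--353, 1995.

\bibitem{Malcev}
A.\,I.~Mal'cev.
\newblock On a correspondence between rings and groups.
\newblock {\em Mat. Sb.}, 50:257--266, 1960.

\bibitem{MS}
D.~McDuff and D.~Salamon.
\newblock {\em $J$-holomorphic curves and symplectic topology}.
\newblock Amer. Math. Soc., second edition, 2012.

\bibitem{Nabutovsky}
A.~Nabutovsky.
\newblock Nonrecursive functions in real algebraic geometry.
\newblock {\em Bull. Amer. Math. Soc.}, 20:61--65, 1989.

\bibitem{Nash}
J.~Nash.
\newblock Real algebraic manifolds.
\newblock {\em Ann. of Math.}, 56:405--421, 1952.

\bibitem{Phillips}
A.~Phillips.
\newblock Smooth maps transverse to a foliation.
\newblock {\em Bull. Amer. Math. Soc.}, 76:792--797, 1970.

\bibitem{Shiota}
M.~Shiota.
\newblock {\em Nash manifolds}.
\newblock Lecture Notes in Math. 1269. Springer, 1987.

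\end{thebibliography}
\end{document}
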